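\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{ques}{Question}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dive}{div}

\title[Minimal submanifolds near the round sphere]{The least volume of a minimal submanifold near the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $2\le k<n$, we decide whether the round metric on $S^n$ locally maximizes, at fixed volume, the least volume of a closed $k$-dimensional minimal submanifold, or equivalently the $k$-width. It does so exactly when $k=2$ and $n\ge4$, or $k=3$ and $n\ge7$. In these cases the maximum is strict up to isometry and we prove a H\"older stability estimate. In particular, for $n\ge4$, every non-round metric close to the round one and of the same volume has an embedded minimal $2$-sphere of area less than $4\pi$.
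\end{abstract}

\maketitle

\section{Introduction}

Let $g_0$ be the unit round metric on $S^n$, and write $|S^n|$ for its volume. For a smooth metric $g$ on $S^n$ and $1\le k<n$, set
\[ a_k(g):=\inf\{\Vol_g(\Sigma);\ \Sigma \textrm{ is a closed minimal submanifold of dimension } k\}. \]
Thus $a_1(g)$ is the length of the shortest closed geodesic, and $a_k(g_0)=|S^k|$. Near $g_0$, the number $a_k(g)$ coincides with the Almgren $k$-width $W_k(g)$, the min-max volume of sweepouts of $S^n$ by $k$-cycles; see Lemma \ref{red}. We refer to Guth \cite{Gu} for non-sharp inequalities between widths and volume. This article concerns the sharp local problem.

\begin{ques}\label{ques}
Does every metric $g$ close enough to $g_0$ in the $C^\infty$ topology satisfy
\begin{equation}\label{ineq}
\frac{a_k(g)}{|S^k|}\le\Big(\frac{\Vol_g(S^n)}{|S^n|}\Big)^{k/n}\ ?
\end{equation}
\end{ques}

For $k=1$ and $n=2$, inequality \eqref{ineq} was conjectured by Babenko and Balacheff. After the infinitesimal results of Balacheff \cite{Ba} and \'Alvarez Paiva-Balacheff \cite{APB}, it was proved by Abbondandolo-Bramham-Hryniewicz-Salom\~ao \cite{ABHS}, and then for $k=1$ and all $n$ by Abbondandolo-Benedetti \cite{AB}. These results are obtained by symplectic methods, and Zoll metrics give equality. For $k=2$ and $n=3$ the answer is negative: Ambrozio-Montezuma \cite{AM} showed that Berger spheres have larger normalized width than the round sphere.

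Related problems have been studied for submanifolds which minimize volume in a homology class. Berger \cite{Be} introduced the higher systoles of projective spaces. Gromov \cite{Gr1,Gr2} proved that the Fubini-Study metric locally maximizes the normalized $2$-systole of $\mathbb{CP}^2$, but not the normalized $2j$-systoles of $\mathbb{CP}^n$ for $2\le j<n$. Recently Marques-Neves-Sun \cite{MNS} proved local rigidity theorems for the least volumes of cycles in flat tori.

On the sphere there are two further difficulties. Great spheres are unstable, and the first variation of their volumes vanishes on all deformations which are odd under the antipodal map. In codimension one, this kernel is what allows the Zoll families of Ambrozio-Marques-Neves \cite{AMN}. We know of no earlier result on Question \ref{ques} for $2\le k\le n-2$.

We answer the question for all $k\ge2$. Our first result is the sharp inequality.

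\begin{theo}\label{th1}
Assume that
\begin{itemize}
\item either $k=2$ and $n\ge4$,
\item or $k=3$ and $n\ge7$.
\end{itemize}
There are $N\in\mathbb N$ and $\epsilon>0$ such that each smooth metric $g$ with $\|g-g_0\|_{C^N}<\epsilon$ has an embedded minimal $k$-sphere $\Sigma$ with
\[ \Vol_g(\Sigma)\le|S^k|\,\big(\Vol_g(S^n)/|S^n|\big)^{k/n}. \]
Unless $g$ has constant curvature, $\Sigma$ can be chosen so that the inequality is strict.
\end{theo}

The restrictions on the dimensions are necessary.

\begin{theo}\label{th2}
Let $2\le k<n$ be any pair not covered by Theorem \ref{th1}, that is $k\ge4$, or $k=3$ and $n\le6$, or $(k,n)=(2,3)$. There are $c>0$ and a smooth family of metrics $g_s$ starting at $g_0$, all with the same volume form, such that $a_k(g_s)\ge|S^k|+cs^2$ for small $s$.
\end{theo}

The case $(2,3)$ is the example of \cite{AM}. Together with Lemma \ref{red}, the two theorems give:

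\begin{coro}
Let $2\le k<n$. The round metric is a local maximum of $W_k/\Vol^{k/n}$ in the $C^\infty$ topology if and only if $k=2$, $n\ge4$ or $k=3$, $n\ge7$.
\end{coro}

To prove these results, we reduce the problem to the minimum of a function $\mc A$ on the Grassmannian of great $k$-spheres. Its linear term is a Radon transform, which detects exactly the even part of the deformation when $n-k\ge2$. The main step is an exact computation of the mean of its quadratic term on every odd tensor harmonic (Proposition \ref{hess}). The sign of the result produces the dichotomy. Both extreme cases of Theorem \ref{th1} are degenerate. For $(k,n)=(3,7)$ the mean tends to zero at high frequency. For $(k,n)=(2,4)$ it has a finite dimensional kernel, which we remove by a highest weight argument.

All our estimates lose derivatives. We conclude by noting that a nonnegative function with small mean is small in $L^1$, and then interpolating. This device is due to Guillarmou-Lefeuvre \cite{GL} in the setting of the marked length spectrum, following Croke-Dairbekov-Sharafutdinov \cite{CDS}; it is also used in \cite{MNS}. It yields the following stability estimate, of which Theorem \ref{th1} is the case $\eta=0$.

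\begin{theo}\label{th3}
Let $k,n$ be as in Theorem \ref{th1}. There are $N,\epsilon,C>0$ with the following property. Let $g$ be smooth, with $\|g-g_0\|_{C^N}<\epsilon$ and $\Vol_g(S^n)=|S^n|$, and let $\eta\in[0,1]$. If every embedded minimal $k$-sphere of $g$ has volume at least $(1-\eta)|S^k|$, then
\[ \|\psi^*g-g_0\|_{C^2}\le C\eta^{2/5} \]
for some $C^3$ diffeomorphism $\psi$.
\end{theo}

We have not tried to optimize $N$ or the exponent $2/5$.

\section{The reduced volume and its expansion}

Throughout, $2\le k<n$ and $q:=n-k$. All $L^2$ products use probability measures, and $\|\cdot\|$ is the $L^2$ norm. The letters $c,C$ denote positive constants depending only on $k,n$. We identify symmetric $2$-tensors with endomorphisms by $g_0$, and write metrics as $g=g_0(e^h\cdot,\cdot)$, abbreviated to $g=e^h$.

\subsection{The reduced volume}
Let $\mc G$ be the Grassmannian of great spheres $\sigma=P\cap S^n$, where $\dim P=k+1$. The normal bundle of $\sigma$ is $\sigma\times P^\perp$. Its Jacobi operator is $J=\Delta_\sigma-k$, where $\Delta_\sigma\ge0$. On spherical harmonics of degree $j$ it has eigenvalue $j(j+k-1)-k$. The kernel, $j=1$, is $T_\sigma\mc G$, and we set $J^{-1}=0$ on it.

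Let $(e_i)$ be an orthonormal frame of $T\sigma$ and let $\nu\in P^\perp$. To a tensor $h$ we associate
\begin{equation}\label{defH}
\tau=\sum_ih(e_i,e_i),\qquad b=h|_{T\sigma\times P^\perp},\qquad
H_\nu=\sum_i\Big(\tfrac12\nabla_\nu h(e_i,e_i)-\nabla_{e_i}h(e_i,\nu)\Big).
\end{equation}
The \emph{Radon transform} $R$ and the quadratic form $Q_\sigma$ are
\[ Rh(\sigma):=\fint_\sigma\tau,\qquad
Q_\sigma(h):=\fint_\sigma\Big(\tfrac18\tau^2+\tfrac14|b|^2\Big)-\tfrac12\cjg H,J^{-1}H\cjd_{L^2(\sigma)}. \]

\begin{lemm}\label{red}
If $\|h\|_{C^5}$ is small and $g=e^h$, there is a $C^1$ function $\mc A$ on $\mc G$ such that:
\begin{enumerate}
\item $|S^k|\min\mc A$ is the volume of an embedded minimal $k$-sphere of $g$;
\item uniformly in $\sigma$,
\begin{equation}\label{taylor}
\mc A(\sigma)=1+\tfrac12Rh(\sigma)+Q_\sigma(h)+\mc O(\|h\|_{C^5}^3);
\end{equation}
\item if $h$ is small enough in $C^\infty$, then $a_k(g)=W_k(g)=|S^k|\min\mc A$.
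\end{enumerate}
\end{lemm}

\begin{proof}
We use the standard Lyapunov-Schmidt reduction, as in \cite{Wh}. The volume density of $e^h$ on $\sigma$ is
$1+\frac12\tau+\frac18\tau^2+\frac14|b|^2+\mc O(|h|^3)$.
When $\sigma$ is moved along a normal field $\phi$, the derivative of $\frac12\fint\tau$ is $\cjg H,\phi\cjd$. Hence the $g$-volume of the normal graph of $\phi$, divided by $|S^k|$, is
\begin{equation}\label{graph}
1+\tfrac12Rh+\fint_\sigma\Big(\tfrac18\tau^2+\tfrac14|b|^2\Big)+\cjg H,\phi\cjd+\tfrac12\cjg J\phi,\phi\cjd+\mc O\big((\|h\|_{C^5}+\|\phi\|_{C^1})^3\big).
\end{equation}
By the implicit function theorem in $C^{2,1/2}$, this volume has a unique small critical point $\phi_\sigma$ in $(\ker J)^\perp$, and $\phi_\sigma=-J^{-1}H+\mc O(\|h\|_{C^5}^2)$. Let $\Sigma_\sigma$ be its graph and $\mc A(\sigma):=\Vol_g(\Sigma_\sigma)/|S^k|$. This gives (2).

The variation fields of $\sigma\mapsto\Sigma_\sigma$ span a space close to $\ker J$, hence complementary to $(\ker J)^\perp$. So $\Sigma_\sigma$ is minimal whenever $d\mc A(\sigma)=0$, which gives (1). Conversely, a submanifold $C^{2,1/2}$-close to a great sphere is the graph of some $\phi\perp\ker J$ over a nearby great sphere $\sigma$. If it is minimal, it equals $\Sigma_\sigma$.

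For (3), let $g_i\to g_0$ smoothly, and let $V_i\ne0$ be stationary integral $k$-varifolds for $g_i$ with mass at most $|S^k|+o(1)$. By monotonicity and compactness \cite{Al}, a subsequence converges to a nonzero stationary integral varifold for $g_0$ of mass at most $|S^k|$. The cone over it has density at most one, so the limit is a great sphere with multiplicity one. By Allard's theorem and elliptic regularity, the $V_i$ converge smoothly, so they are of the form $\Sigma_\sigma$ for large $i$. Thus, near $g_0$, every nonzero stationary integral varifold has mass at least $|S^k|\min\mc A$. This settles the claim for $a_k$. Since $W_k$ is the mass of such a varifold \cite{Alm,Pi}, it also gives $W_k\ge|S^k|\min\mc A$.

Finally, let $\sigma$ minimize $\mc A$, and let $\Phi$ be a diffeomorphism close to the identity with $\Phi(\sigma)=\Sigma_\sigma$. The spheres $\sigma_y=(P+y)\cap S^n$, for $y\in P^\perp$ with $|y|\le1$, form a sweepout. The function $y\mapsto\Vol_g(\Phi(\sigma_y))$ is uniformly close to $|S^k|(1-|y|^2)^{k/2}$, is $C^2$-close to it on $|y|\le\frac12$, and is critical at $0$. Its maximum is therefore at $0$, and $W_k\le\Vol_g(\Sigma_\sigma)$.
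\end{proof}

The volume form of $e^h$ is $e^{\tr h/2}$ times that of $g_0$, and $\fint_{\mc G}Rh=\frac kn\fint\tr h$. So, if $\Vol_g(S^n)=|S^n|$,
\begin{equation}\label{mean}
\fint_{\mc G}\mc A=1+\bar Q(h)+\mc O(\|h\|_{C^5}^3),\qquad
\bar Q(h):=\fint_{\mc G}Q_\sigma(h)\,d\sigma-\frac k{8n}\|\tr h\|^2.
\end{equation}

\subsection{Tensor harmonics}\label{harm}
We recall some standard facts \cite{Yo,RO,Bo}. A tensor is TT if it is trace-free and divergence-free. Every symmetric $2$-tensor can be written
\begin{equation}\label{york}
h=h'+\mc L_Xg_0,\qquad h'=2fg_0+h^{TT},
\end{equation}
with $f$ orthogonal to the linear functions. The tensor $h'$ is unique. The maps $h\mapsto h'$ and $h\mapsto X$ (with $X$ orthogonal to the Killing fields) are bounded from $H^s$ to $H^s$ and to $H^{s+1}$ respectively.

Let $U_l$ be the space of tensors $2fg_0$ with $f$ a spherical harmonic of degree $l$. The TT tensors decompose as $\bigoplus_{l\ge2}V_l$. Here $V_l$ consists of the symmetric matrices $h(x)$ whose entries are homogeneous harmonic polynomials of degree $l$ on $\R^{n+1}$, with $h(x)x=0$, $\tr h=0$ and $\dive h=0$. One has $\dim V_l\asymp l^{n-1}$.

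The $U_l$ and $V_l$ are pairwise inequivalent irreducible representations of $O(n+1)$, with highest weights $(l,0,\dots)$ and $(l,2,0,\dots)$. The tensors $\mc L_Xg_0$ only involve the weights $(l,0,\dots)$ and $(l,1,0,\dots)$. The antipodal map acts on $U_l$ and $V_l$ by $(-1)^l$, so $R$ vanishes on them for odd $l$. Being invariant, $\bar Q$ is diagonal on $\bigoplus U_l\oplus\bigoplus V_l$ and is a multiple of $\|\cdot\|^2$ on each summand.

\section{The mean second variation and stability estimates}

For $l\ge1$ we write
\[ \Lambda=l(l+n-1),\qquad L=\Lambda-n=(l-1)(l+n),\qquad \kappa=\Lambda+2(n-1). \]

\subsection{Gegenbauer polynomials}
Let $G=G_l$ be the polynomial of degree $l-1$ such that
\begin{equation}\label{ode}
(1-t^2)G''-(n+2)tG'+LG=0,\qquad G(1)=1.
\end{equation}
It is a multiple of the Gegenbauer polynomial $C_{l-1}^{((n+1)/2)}$. We regard functions of $t$ as zonal functions on $S^k$, so that $J=-(1-t^2)\partial_t^2+kt\partial_t-k$. Put $Y:=L-k-J$. Equation \eqref{ode} and its derivative give
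\begin{equation}\label{Yrule}
\begin{split}
(q+2)\,tG'&=YG,\\
(q+2)(q+4)\,G''&=\big[Y^2+(q+2)(n+1)Y-(q+2)^2L\big]G.
\end{split}
\end{equation}
For even $l$, let $\beta_lt$ be the component of $G_l$ in $\ker J$. For odd $l$ that component vanishes, and we set $\Gamma_l:=(J^{-1}G_l)(1)$; thus $\Gamma_1=-1/k$. For odd $l\ge3$, define
\begin{equation}\label{defz}
z_l:=\frac1L\Big(1+\frac{k\Lambda}{n}\Gamma_l\Big),\qquad
\mc E_l:=(k-1)(n-1)-(q-1)\kappa z_l.
\end{equation}

\begin{lemm}\label{signs}
We have $\beta_l\ge cl^{-k}$ and $z_l\ge cl^{-3}$. Moreover:
\begin{enumerate}
\item if $k,n$ are as in Theorem \ref{th1}, then $\mc E_l\le-cl^{-2}$ for all odd $l\ge3$, except that $\mc E_3=0$ when $(k,n)=(2,4)$;
\item if $k\ge4$, or if $k=3$ and $n\le6$, then $\mc E_l$ has a positive limit as $l\to\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
The Gegenbauer polynomials $C_d=C_d^{(\lambda)}$ satisfy
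$tC_d'-dC_d=tC_{d-2}'+(d+2\lambda-2)C_{d-2}$.
With \eqref{Yrule} and the values $C_d(1)$, this gives for $l\ge3$
\[ \big[(l-2)(l+k-1)-J\big]G_l=\frac{(l-1)(l-2)}{(l+n-1)(l+n-2)}\big[(l+q-2)(l+n-1)-J\big]G_{l-2}. \]
Put $\alpha_l=\frac{(l-1)(l+q-2)}{(l+k-1)(l+n-2)}=1-\frac{2k}l+\mc O(l^{-2})$. For even $l$, projecting on $\ker J$ gives $\beta_l=\alpha_l\beta_{l-2}$. Since $\beta_2=1$, we get $\beta_l\ge cl^{-k}$. For odd $l$, applying $J^{-1}$ and evaluating at $1$ gives
\begin{equation}\label{recG}
\Gamma_l=\alpha_l\Gamma_{l-2}+\frac{n(2l+n-3)}{(l-2)(l+k-1)(l+n-1)(l+n-2)}.
\end{equation}
Substituting $\Gamma_l=n(Lz_l-1)/(k\Lambda)$, this becomes
\begin{equation}\label{recz}
\begin{split}
&(l-2)(l+n)(l+k-1)(l+n-3)\,z_l\\
&\qquad=l(l-3)(l+q-2)(l+n-1)\,z_{l-2}+2(k-1)(2l+n-3),
\end{split}
\end{equation}
where the first term on the right is absent for $l=3$. Hence $z_l\ge cl^{-3}$, and $z_3=\frac{2(k-1)}{n(k+2)}$.

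If $k=3$, the solution of \eqref{recz} is $z_l=4/((l+2)(l+n-3))$. Therefore
\[ \mc E_l=2(7-n)-\frac{16(n-4)}{(l+2)(l+n-3)}, \]
which proves both claims for $k=3$.

If $k\ge4$, then $w_l=l^2z_l$ satisfies
\[ w_l=\Big(1-\frac{2(k-2)}l+\mc O(l^{-2})\Big)w_{l-2}+\frac{4(k-1)}l+\mc O(l^{-2}). \]
Thus $w_l\to\frac{2(k-1)}{k-2}$, and $\mc E_l\to\frac{k-1}{k-2}\big((n-1)(k-4)+2k\big)>0$.

If $k=2$ and $n\ge4$, then $\mc E_l=(n-3)\big(1+\frac2{n-3}-\kappa z_l\big)$. First,
$\mc E_3=-3(n-4)(n+1)/(2n)$.
Next, \eqref{recG} telescopes to
\[ (l+1)(l+n-2)\Gamma_l=nS_l,\qquad
S_l:=\frac1n+\frac1{n+2}+\sum_{5\le i\le l,\ i\text{ odd}}\Big(\frac1{i-2}+\frac1{i+n-1}\Big). \]
As $\kappa>(l+1)(l+n-2)$ and $\kappa>\Lambda>L$, we get $\kappa z_l>1+2S_l$. The sequence $S_l$ increases. For $n\ge5$ we have $S_5>\frac13+\frac1n>\frac1{n-3}$. For $n=4$ we have $S_7=\frac{47}{40}>1$, while \eqref{recz} gives $\kappa z_5=\frac{92}{27}>3$. Hence $\mc E_l\le-c$ for $l\ge5$.
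\end{proof}

\subsection{The covariance of $H$}
The nonlocal term of $\bar Q$ is computed by the following formula.

\begin{prop}\label{cov}
Let $l\ge2$, and let $\chi$ be a function on the spectrum of $J$. For $h=2fg_0\in U_l$,
\begin{equation}\label{covU}
\fint_{\mc G}\cjg H,\chi(J)H\cjd=\frac{k^2q\Lambda}{n}\,(\chi(J)G_l)(1)\,\|f\|^2.
\end{equation}
For $h\in V_l$,
\begin{equation}\label{covV}
\fint_{\mc G}\cjg H,\chi(J)H\cjd=\frac{q\,\big(\chi(J)\mc P(J)G_l\big)(1)}{2n(n-1)(n-2)(n+1)L}\,\|h\|^2,
\end{equation}
where
\[ \mc P(J)=(q-1)k\Lambda\kappa+\big[2n(q-1)L+q(3n^2-3n+2)-2n^2\big]J+(n-2)J^2. \]
\end{prop}

\begin{proof}
Take for $h$ an isotropic Gaussian element of $U_l$ or $V_l$. By invariance, for $x,y\in\sigma$ we have $\E[H(x)\cdot H(y)]=\Psi(t)$, where $t=x\cdot y$. Hence $\E\cjg H,\chi(J)H\cjd=(\chi(J)\Psi)(1)$ for every $\sigma$, and by Schur's lemma it suffices to compute $\Psi$.

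For $U_l$, normalize $\E f(x)^2=1$. The covariance of $f$ is the zonal harmonic of degree $l$, whose derivative is $\frac\Lambda nG_l$. As $H_\nu=k\nabla_\nu f$, we get \eqref{covU}.

\emph{Step 1: the covariance of $h\in V_l$.}
Normalize $\E h_x(T)^2=|T|^2$ for trace-free $T$, so that $\E\|h\|^2=(n-1)(n+2)/2$. Identify $T_xS^n$ and $T_yS^n$ by parallel transport along the geodesic from $x$ to $y$, of length $r$ and direction $e$. Put $E=e^\perp$ and $m=n-1$. By $O(E)$-invariance, for trace-free symmetric $T,T'$,
\[ K(T,T'):=\E[h_x(T)h_y(T')]=\tfrac nmA_0T_{ee}T'_{ee}+2A_1\sum_aT_{ea}T'_{ea}+A_2\cjg T^0,T'^0\cjd. \]
Here $a$ runs over a basis of $E$, and $T^0$ is the trace-free part of $T|_E$. The $A_i$ are functions of $t=\cos r$ with $A_i(1)=1$. The form $K$ is extended by zero on multiples of the metric.

For $v\in E$, let $\rho_v$ be the infinitesimal rotation $e\mapsto v$, $w\mapsto-\cjg v,w\cjd e$ (for $w\in E$), acting on tensors as a derivation. Moving $y$ by $\sin r\,v$ turns the geodesic by $\rho_v$ at $x$ and by $t\rho_v$ at $y$. So $K$, like any invariant two-point tensor, satisfies
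\begin{equation}\label{rule}
\begin{split}
\sin r\,\nabla^y_vK(T,T')&=-K(\rho_vT,T')-tK(T,\rho_vT'),\\
\sin r\,\nabla^x_vK(T,T')&=tK(\rho_vT,T')+K(T,\rho_vT'),
\end{split}
\end{equation}
and $\nabla_e^y=\partial_r$. The equation $\dive h=0$ at $y$ then reads
\[ A_1=tA_0-\tfrac{1-t^2}{n}A_0',\qquad (n-\tfrac2m)A_2=ntA_1-(1-t^2)A_1'-\tfrac2mA_0. \]
Evaluate the matrix $h(y)$ on the constant vector $x$. This shows that $y\mapsto\sin^2r\,A_0T_{ee}$ is a spherical harmonic of degree $l$, of angular degree $2$ about $x$. Hence $A_0$ is a multiple of $C_{l-2}^{((n+3)/2)}$, that is,
\[ A_0=F',\qquad F:=\tfrac{n+2}{L}G_l. \]
Put $D=n(n-2)(n+1)/m$ and $Z=t(A_2-A_0)/(1-t^2)$. Using \eqref{ode} we find
\[ nA_1=LF-2tF',\qquad DA_2=(n-2)\big(LtF+\tfrac2mF'\big)-(L+2)(1-t^2)F', \]
and therefore
\begin{equation}\label{aux}
\begin{gathered}
DA_2'=\Lambda(LF-2tF')+\tfrac{2(n-2)}mF'',\qquad \frac{A_1-tA_2}{1-t^2}=-\frac{F''}n-Z,\\
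DZ=-(L+2)tF'-(n-2)(LF+F'').
\end{gathered}
\end{equation}

\emph{Step 2: transverse derivatives.}
For $v,w\in E$, two applications of \eqref{rule} give
\[ \begin{split}
\nabla_v^x\nabla_w^yK(T,T')=\cjg v,w\cjd\partial_tK(T,T')-\frac1{1-t^2}\Big[&tK(\rho_w\rho_vT,T')+t^2K(\rho_vT,\rho_wT')\\
&+K(\rho_wT,\rho_vT')+tK(T,\rho_w\rho_vT')\Big].
\end{split} \]
If $T,T'\in S^2E$, then
\[ \begin{gathered}
K(T,T')=A_2\cjg T,T'\cjd+\tfrac1m\big(\tfrac1nA_0-A_2\big)\tr T\tr T',\qquad
K(\rho_vT,\rho_wT')=2A_1\cjg Tv,T'w\cjd,\\
K(\rho_w\rho_vT,T')=-2A_2\cjg Tv,T'w\cjd+\tfrac2m(A_2-A_0)T(v,w)\tr T'.
\end{gathered} \]
Let $\Theta\in E\otimes S^2E$, with traces $\delta_c=\sum_a\Theta_{aac}$ and $\theta_a=\sum_c\Theta_{acc}$, and let $I=\sum\Theta_{abc}\Theta_{bac}$. It follows that
\begin{equation}\label{theta}
\begin{split}
\E[\nabla h_x(\Theta)\nabla h_y(\Theta)]={}&A_2'|\Theta|^2+\tfrac1m\big(\tfrac1nA_0'-A_2'\big)|\theta|^2-\tfrac4mZ\,\delta\cdot\theta\\
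&+2A_1|\delta|^2-2\,\frac{A_1-tA_2}{1-t^2}\,(|\delta|^2+I).
\end{split}
\end{equation}

\emph{Step 3: conclusion.}
Since $h$ is TT, \eqref{defH} can be rewritten as a sum over an orthonormal basis $(\mu)$ of $P^\perp\subset E$:
\begin{equation}\label{Hnormal}
H_\nu=\sum_\mu\Big(\nabla_\mu h(\mu,\nu)-\tfrac12\nabla_\nu h(\mu,\mu)\Big).
\end{equation}
Thus $H_\nu=\nabla h(\Theta)$, where $\Theta_{abc}=\frac12(\delta_{ab}\nu_c+\delta_{ac}\nu_b-\nu_a\delta_{bc})$ with indices in $P^\perp$. For unit $\nu$,
\[ |\Theta|^2=\tfrac{3q-2}4,\qquad I=\tfrac{2-q}4,\qquad\delta=\tfrac q2\nu,\qquad\theta=\tfrac{2-q}2\nu. \]
Insert these values and \eqref{aux} in \eqref{theta}, and sum over $\nu$. We obtain
\[ \tfrac4q\,n(n-2)(n+1)\Psi=c_1LF-2c_2(q+2)\,tF'+(n-2)(q+2)(q+4)F'', \]
where
\[ \begin{split}
c_1&=\big[m(3q-2)-(q-2)^2\big]\Lambda+2(n-2)\big[m(q-2)+4q\big],\\
c_2&=(nq-2)(L+2)+(n-2)\big[n(2q-1)+q-1\big].
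\end{split} \]
By \eqref{Yrule}, the right-hand side is
\[ \Big[c_1L-2c_2Y+(n-2)\big(Y^2+(q+2)(n+1)Y-(q+2)^2L\big)\Big]F. \]
With $Y=L-k-J$, the bracket expands to $\mc P(J)$. Dividing by $\E\|h\|^2$ gives \eqref{covV}.
\end{proof}

\begin{prop}\label{hess}
Let $l\ge3$ be odd. Then
\[ \begin{aligned}
\bar Q(h)&=-\tfrac{kq}2Lz_l\,\|f\|^2&&\text{for }h=2fg_0\in U_l,\\
\bar Q(h)&=\frac{q\,\mc E_l}{4(n-1)(n-2)(n+1)}\,\|h\|^2&&\text{for }h\in V_l.
\end{aligned} \]
\end{prop}

\begin{proof}
On $U_l$, the local terms of $\bar Q$ give $\frac12(k^2-kn)\|f\|^2$, and the first formula follows from \eqref{covU} and \eqref{defz}.

On $V_l$, with the normalization of Step 1, $\E\tau^2=kq/n$ and $\E|b|^2=kq/2$. So the local terms give $\frac{kq(n+1)}{4n(n-1)(n+2)}\|h\|^2$. By \eqref{ode}, $(JG_l)(1)=k\big(\frac L{n+2}-1\big)$. Together with $k\Lambda\Gamma_l=n(Lz_l-1)$, this yields
\[ \big(J^{-1}\mc P(J)G_l\big)(1)=L\Big[n(q-1)(\kappa z_l+1)+\frac{k(n-2)}{n+2}\Big]. \]
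Now use \eqref{covV} and the identity $k(n-2)-(q-1)=(k-1)(n-1)$.
\end{proof}

\subsection{Stability estimates}
The first estimate controls the even part of a deformation.

\begin{lemm}\label{even}
If $q\ge2$ and $h=2fg_0+h^{TT}$ is even, then $\|h\|_{H^{-2n}}\le C\|Rh\|_{L^1(\mc G)}$.
\end{lemm}

\begin{proof}
Let $w$ belong to $U_l$ or $V_l$, with $l\ge2$ even. For $\phi\in\ker J=T_\sigma\mc G$ we have $d(Rw)(\phi)=2\cjg H,\phi\cjd$. Apply Proposition \ref{cov} with $\chi$ the indicator function of $0$. Since $\mc P(0)=(q-1)k\Lambda\kappa$ and $\beta_l\ge cl^{-k}$, we get $\|d(Rw)\|^2\ge cl^{2-k}\|w\|^2$. By equivariance, $Rw$ is an eigenfunction of the Casimir operator with eigenvalue $\mc O(l^2)$. Hence $\|Rw\|^2\ge cl^{-k}\|w\|^2$.

Now let $w$ be the component of $h$ in $U_l$ or $V_l$. The images under $R$ of the different components are orthogonal, so
\[ cl^{-k}\|w\|^2\le\cjg Rh,Rw\cjd\le C\|Rh\|_{L^1}\|w\|_{C^0}\le Cl^{n/2}\|Rh\|_{L^1}\|w\|. \]
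The component in $U_0$ is bounded by $C|\fint Rh|$. Summing over $l$ gives the result.
\end{proof}

The second estimate deals with the kernel of $\bar Q$ found in Lemma \ref{signs}.

\begin{lemm}\label{cartan}
Let $(k,n)=(2,4)$, and let $\Pi$ be the projection of $L^2(\mc G)$ onto its isotypic component of highest weight $(6,4)$ under $SO(5)$. Then $\Pi$ is bounded from $L^1$ to $L^2$, it satisfies $\Pi1=0$ and $\Pi R=0$, and
\[ \|\Pi\,Q_\bullet(h)\|\ge c\|h\|^2\qquad\text{for all }h\in V_3. \]
\end{lemm}

\begin{proof}
The projection has finite rank and a smooth kernel. The weight $(6,4)$ does not occur among symmetric $2$-tensors, so $\Pi R=0$.

Extend $Q$ to a complex linear equivariant map $S^2(V_3\otimes\mathbb C)\to C^\infty(\mc G)$. The weight $(6,4)$ occurs exactly once in the source, as the Cartan square of the weight $(3,2)$. The projection of $h\otimes h$ to this summand is nonzero whenever $h\ne0$. Indeed, by the Borel-Weil theorem it is the square of a nonzero holomorphic section over a connected manifold. By Schur's lemma and compactness of the unit sphere of $V_3$, it thus suffices to show that $Q$ does not vanish on the square of a highest weight vector.

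Such a vector is $h=u\,(u\,dv-v\,du)^{\otimes2}$, where $u=x_1+ix_4$ and $v=x_2+ix_5$. Take $\sigma=\{x_4=x_5=0\}$. With bilinear products, and using \eqref{Hnormal},
\[ \tau^2=-b\cdot b=x_1^2(x_1^2+x_2^2)^2,\qquad H=i\big(\tfrac52x_1^2-\tfrac12x_2^2,\ 3x_1x_2\big). \]
We have $\fint\tau^2=\frac8{35}$. The components of $H/i$ of degrees $0$ and $2$ have squared norms $\frac49$ and $\frac{58}{45}$, and $J$ acts on them by $-2$ and $4$. Therefore
\[ Q_\sigma(h)=-\frac1{35}+\frac12\Big(\frac{58}{180}-\frac29\Big)=\frac3{140}\ne0.\qedhere \]
\end{proof}

\section{Proofs of the main results}

\subsection{Reduction of the problem}
We use the following form of Ebin's slice theorem \cite{Eb}.

\begin{lemm}\label{slice}
Let $N\ge3$. If $\|g-g_0\|_{C^{N,1/2}}$ is small, there is a $C^{N+1}$ diffeomorphism $\psi$ such that $h_0:=\psi^*g-g_0$ is divergence-free for $g_0$ and $\|h_0\|_{C^N}\le C_N\|g-g_0\|_{C^{N,1/2}}$.
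\end{lemm}

\begin{proof}
For a small vector field $X\in C^{N+1,1/2}$, put $\varphi(x)=\exp_xX(x)$ and
\[ \Phi(X,g):=\dive_{\varphi^*g_0}g\in C^{N-1,1/2}. \]
The map $\Phi$ is smooth. Its derivative in $X$ at $(0,g_0)$ is $X\mapsto-\dive\mc L_Xg_0$, which is elliptic and self-adjoint, with kernel the space $\mathfrak k$ of Killing fields. The implicit function theorem gives $X=\mc O(\|g-g_0\|_{C^{N,1/2}})$ such that $\Phi(X,g)$ lies in $\mathfrak k^\flat$. Being a divergence, $\Phi(X,g)$ also annihilates the Killing fields of $\varphi^*g_0$, which are close to those of $g_0$. Hence it is zero, and we take $\psi=\varphi^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{th1} and Theorem \ref{th3}}
Put $p=n+10$, and choose $N$ with $(N-p)/(N+2n)\ge0.95$. Interpolation between Sobolev spaces gives
\begin{equation}\label{interp}
\|w\|_{H^N}\le C\quad\Longrightarrow\quad\|w\|_{H^p}\le C'\|w\|_{H^{-2n}}^{0.95}.
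\end{equation}
We prove Theorem \ref{th3} with $N+1$ in place of $N$. Let $h_0$ be given by Lemma \ref{slice}, and set
\[ \eps:=\|h_0\|_{H^p},\qquad\delta:=\max(\eps,\eta^{1/3})\le1. \]
Write $h_0=h'+\mc L_Xg_0$ as in \eqref{york}. Then $h_0$ is the orthogonal projection of $h'$ on the divergence-free tensors, so $\eps\asymp\|h'\|_{H^p}$. Moreover $\|h'\|_{H^N}\le C$. Pull back $g_0+h_0$ by the flow of $-X$ at time one, and take the logarithm. We find that $g$ is isometric to $e^h$, with
\[ \|h-h'\|_{C^5}\le C\eps^2,\qquad\|h\|_{C^5}\le C\eps. \]
Let $\mc A$ be the reduced volume of $e^h$. By Lemma \ref{red}(1) and the hypothesis, $\mc A-1+\eta\ge0$. The $L^1$ norm of this function is therefore its mean, and \eqref{mean} gives
\begin{equation}\label{L1}
0\le\|\mc A-1+\eta\|_{L^1}\le\bar Q(h')+C\delta^3.
\end{equation}
Split $h'=h_++h_-$ into its even and odd parts.

\emph{The even part.} The right-hand side of \eqref{L1} is $\mc O(\delta^2)$, so \eqref{taylor} gives $\|Rh'\|_{L^1}\le C\delta^2$. Since $Rh'=Rh_+$, Lemma \ref{even} and \eqref{interp} give
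\[ \|h_+\|_{H^p}\le C\delta^{1.9}. \]
In particular $\bar Q(h')=\bar Q(h_-)+\bar Q(h_+)=\bar Q(h_-)+\mc O(\delta^3)$.

\emph{The odd part.} Let $h_*$ be the component of $h_-$ in $V_3$ if $(k,n)=(2,4)$, and let $h_*=0$ otherwise. Recall that $h'$ has no component in $U_1$. By Proposition \ref{hess} and Lemma \ref{signs},
\[ \bar Q(h_-)\le-c\|h_--h_*\|_{H^{-1}}^2. \]
So \eqref{L1} implies both $\|h_--h_*\|_{H^{-1}}\le C\delta^{3/2}$ and $\|\mc A-1\|_{L^1}\le C\delta^3$. With \eqref{interp}, we deduce
\begin{equation}\label{almost}
\|h'-h_*\|_{H^p}\le C\delta^{1.4}.
\end{equation}

\emph{The kernel.} If $(k,n)=(2,4)$, apply $\Pi$ to \eqref{taylor}. Since $\Pi$ annihilates $1$ and $Rh$, we get $\|\Pi\,Q_\bullet(h)\|\le C\delta^3$. By \eqref{almost}, $Q_\sigma(h)=Q_\sigma(h_*)+\mc O(\delta^{2.4})$ uniformly in $\sigma$. Lemma \ref{cartan} then gives $\|h_*\|_{H^p}\le C\|h_*\|\le C\delta^{1.2}$.

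In all cases we have shown that $\eps\le C\delta^{1.2}$. If $\delta=\eps$, this forces $\eps=0$, provided that $g$ is close enough to $g_0$. Otherwise it reads $\eps\le C\eta^{2/5}$. Since $H^p\subset C^2$, Theorem \ref{th3} follows.

For Theorem \ref{th1}, rescale $g$ so that its volume is $|S^n|$. Either some embedded minimal $k$-sphere has volume less than $|S^k|$, or Theorem \ref{th3} applies with $\eta=0$. In the second case $g$ is round, and a great sphere gives equality. \qed

\subsection{Proof of Theorem \ref{th2}}
It suffices to find a smooth trace-free tensor $h$ such that
\begin{equation}\label{goal}
Rh=0,\qquad Q_\sigma(h)>0\quad\text{for every }\sigma\in\mc G.
\end{equation}
Indeed, $g_s=e^{sh}$ then has the volume form of $g_0$, and Lemma \ref{red} gives $a_k(g_s)\ge|S^k|+cs^2$.

If $(k,n)=(2,3)$, take the TT tensor $h=3\alpha\otimes\alpha-g_0$, where $\alpha$ is dual to the unit Hopf field. Let $\nu$ be a unit normal to $\sigma$. Then $\alpha(\nu)$ is a linear coordinate on $\sigma$, so $\tau=1-3\alpha(\nu)^2$ is nonzero with mean zero. By \eqref{Hnormal}, $H=3\alpha(\nu)(\nabla_\nu\alpha)(\nu)=0$. This proves \eqref{goal}.

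In the remaining cases $k\ge3$, and Lemma \ref{signs}(2) applies. It only gives positivity of $Q_\sigma$ on average over $\sigma$; to obtain it for every $\sigma$, we choose $h$ at random. For large $\ell$, let $(h_i)_{i\le d}$ be an orthonormal basis of the sum of the spaces $V_l$ with $l$ odd and $\ell\le l\le2\ell$. Thus $d\asymp\ell^n$. Put
\[ h=d^{-1/2}\sum_i\xi_ih_i, \]
where the $\xi_i$ are independent standard Gaussian variables. Then $h$ is trace-free and odd, so $Rh=0$. Write $Q_\sigma(h)=\cjg M\xi,\xi\cjd$ with $M=M_\sigma$ symmetric. By invariance and Proposition \ref{hess}, $\tr M\ge c_0>0$, with $c_0$ independent of $\sigma$ and of large $\ell$.

Decompose $M=M_1+M_2-M_3$ into three nonnegative matrices. Here $M_1$ comes from the terms in $\tau^2$ and $|b|^2$, $M_2$ comes from the negative eigenspace of $J$, and $M_3$ comes from its positive eigenspaces. Restriction to $\sigma$ is bounded from $H^{q/2+1/4}(S^n)$ to $L^2(\sigma)$, and $H$ involves one derivative of $h$. Hence
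\[ \|M_j\|_{\rm op}\le Cd^{-1}\ell^{q+5/2}\le C\ell^{5/2-k}\le C\ell^{-1/2},\qquad j=1,2,3. \]
We have $\tr M_1\le C\,\E\|h\|^2=C$. The matrix $M_2$ has rank at most $q$, so $\tr M_2\le C$. Finally $\tr M_3\le\tr M_1+\tr M_2$, because $\tr M>0$. It follows that $\|M\|_{\rm HS}^2\le C\ell^{-1/2}$. The Hanson-Wright inequality \cite{RV} states that
\[ \mathbb P\big(|\cjg M\xi,\xi\cjd-\tr M|>u\big)\le2\exp\Big(-c\min\big(u^2\|M\|_{\rm HS}^{-2},\,u\|M\|_{\rm op}^{-1}\big)\Big). \]
Therefore $\mathbb P(Q_\sigma(h)<c_0/2)\le2e^{-c\sqrt\ell}$ for each $\sigma$.

For a rotation $\gamma$ we have $Q_{\gamma\sigma}(h)=Q_\sigma(\gamma^*h)$ and $\|\gamma^*h-h\|\le C\ell\,\mathrm{dist}(\gamma,\mathrm{Id})\|h\|$. So, on the event $\|h\|^2\le2$, which has probability at least $\frac12$, the function $\sigma\mapsto Q_\sigma(h)$ is $C\ell^{n+1}$-Lipschitz. Take an $\ell^{-n-2}$-net of $\mc G$ of cardinality polynomial in $\ell$. For large $\ell$, with positive probability, $\|h\|^2\le2$ and $Q_\sigma(h)\ge c_0/2$ at all points of the net. For such an $h$ we have $Q_\sigma(h)\ge c_0/4$ on all of $\mc G$, which proves \eqref{goal}. \qed

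\end{document}
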